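# Cutoff for the Thorp shuffle at the entropy bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Thorp shuffle of $n=2^d$ cards has cutoff at time $2\log_2 n$, with window $O((\log\log n)^4)$. This matches the lower bound obtained by counting coin tosses. The best previous upper bound was $1600\log_2 n$, and cutoff was open.

## 1. Introduction

In the Thorp shuffle [1], the deck is cut into two equal piles. The $j$-th cards of the two piles are dropped consecutively, in an order decided by a fair coin, independently for each $j$. Throughout, $n=2^d$, the law of the deck after $t$ shuffles is $\mu_t$, and $t_{\rm mix}(\varepsilon)$ is the total variation mixing time.

For riffle shuffles with uniformly random interleaving, cutoff was proved by Bayer and Diaconis [2], and for general cuts by Sellke, Shi and Wang [3]. The latter name non-uniform interleaving as the main remaining challenge. They single out the Thorp and clumpy shuffles, and note that cutoff is not known for any version of either.

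For the Thorp shuffle, upper bounds include $O(d^{44})$ by Morris [4], $O(d^{29})$ by Montenegro and Tetali [5], $O(d^4)$ and $O(d^3)$ by Morris [6, 7], and $O(d^{5/3})$ by Jiang [8]. The optimal order was obtained in 2026 by OpenAI [9, 10], with the bound $1600d$. That work explicitly leaves the leading constant and cutoff open.

The known lower bound is by counting. Since $t$ shuffles use $tn/2$ coins, for $t\le 2d-3$ they reach at most a fraction $2^{tn/2}/n!\le (e/2^{3/2})^n=o(1)$ of all permutations. We show that this bound is asymptotically sharp.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $d\ge2$ and $t\ge 2d+C\log^4 d$,*
$$\frac1{n!}\sum_{g\in S_n}\big(n!\,\mu_t(g)-1\big)^2\le \frac Cd .$$
*Consequently, for each fixed $\varepsilon\in(0,1)$ and all large $n=2^d$,*
$$2\log_2n-2\le t_{\rm mix}(\varepsilon)\le 2\log_2 n+O\big((\log\log n)^4\big).$$

Thus the Thorp shuffle produces a nearly uniform permutation from $(1+o(1))\log_2 n!$ random bits. In network terms, a shuffle-exchange network with $2d+O(\log^4d)$ stages realizes almost every permutation, and almost all of them in nearly the same number of ways. We do not treat deck sizes other than powers of two, and we do not claim that the window is optimal.

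**Outline.** Call $d$ consecutive shuffles a *sweep*. It suffices to show that slightly more than one sweep has small Schatten 4-norm on the nontrivial part of the regular representation. The proof has three parts.

1. The 4-norm of a sweep is given by the collision probability of a random Beneš network. We bound it with the sharp exponent, using a new inequality for cycles of spread matchings (§§3–4).
2. For representations with a very long first row, we combine this bound with a cancellation over card paths (§5).
3. For the other representations, a collision bound cannot give decay. We encode the walk as a polynomial in a complex Gaussian matrix, and obtain decay from the three-circles theorem applied to a complex multiple of the Föllmer drift (§§6–8).

**Sources of ideas.** A sweep followed by its reverse was studied in [4], and its recursive structure is used in [11, 10]. The paper [10] bounds the $1.001$-th moment of its density through cycle counts, whereas we need the second moment. Cancellation of contact-free paths, and replacing small central subnetworks by uniform permutations, also appear in [10]. Spread weights are as in [12]. The proof of Lemma 5 begins with a variant of correlation rounding [13]. Lemma 3 is an analogue of the permanent inequality of [14]. Beyond textbook facts, the only result we quote is Föllmer's theorem, stated in §7.

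## 2. Preliminaries

Constants $C,c>0$ are absolute and may change from line to line. Logarithms are natural and $d\ge2$. We write $\mathrm{KL}$ for relative entropy, and use the entropy inequality $\mathbb E_{\nu'}f\le \mathrm{KL}(\nu'\|\nu)+\log\mathbb E_\nu e^f$.

### The walk

Identify positions with $\Omega=\{0,1\}^d$. One shuffle sends $(x_1,v)$ to $(v,x_1+\xi_v)$, with independent fair bits $\xi_v$. Undo the deterministic rotation of coordinates. Then step $i$ swaps the cards across each cube edge in direction $i\bmod d$, independently with probability $1/2$. These edges are the *switches* of step $i$.

View measures as elements of $\mathbb C[S_n]$. The law $P_i$ of step $i$ is an orthogonal projection. Put
$$P_{[a,b]}=P_b\cdots P_a,\qquad T=P_{[1,d]}.$$
Products over intervals of equal length are conjugate. A reversed sweep is a sweep with the coordinates renamed.

Let $V_\lambda$ be the irreducible representation indexed by $\lambda\vdash n$, of dimension $f^\lambda$. For matrices, $\|\cdot\|_p$ is the Schatten norm. For $F\in\mathbb C[S_n]$ we use the regular representation:
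$$\|F\|_p^p=\sum_\lambda f^\lambda\|F(\lambda)\|_p^p,\qquad \|F\|_2^2=n!\sum_g|F(g)|^2 .$$
The *level* of $\lambda$ is $n-\lambda_1$. Let $\mathsf e_k$ and $\mathsf e_{\ge k}$ be the central projections onto level $k$ and onto levels at least $k$.

**Theorem 2.** *If $s\ge d+C\log^4d$, then $\|\mathsf e_{\ge1}P_{[1,s]}\|_4^4\le C/d$.*

Theorem 1 follows. Its left side equals $\|\mathsf e_{\ge1}P_{[1,t]}\|_2^2$, which for $t\ge2s$ is at most $\|\mathsf e_{\ge1}P_{[1,s]}\|_4^4$ by Hölder's inequality.

### Branching

Let $\lambda$ have level $k$, and let $\bar\lambda$ be $\lambda$ with its first row removed. By the branching rule,
$$\dim V_\lambda^{S_{n-k}}=f^{\bar\lambda},\qquad V_\lambda^{S_j}=0\ \ (j>n-k),\qquad f^\lambda\le\binom nk f^{\bar\lambda}. \tag{1}$$

### Blocks

Let $I$ be an interval of $m\le d$ directions, and put $q=2^m$. An *$I$-block* is a subcube spanned by these directions. The group preserving every $I$-block is $S_q^{\,n/q}$. The *total level* of one of its irreducibles $\bigotimes_bV_{\mu_b}$ is the sum of the levels $k_b$ of the $\mu_b$.

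Let $\mathsf e^I_u$ be the projection onto total level at most $u$. It commutes with $P_I$. For $S\subset\Omega$, let $\Pi^I_S$ be the uniform measure on permutations that preserve every $I$-block and fix $S$ pointwise. Coefficientwise,
$$\Pi^I_S\le q^{|S|}\,\Pi^I_\varnothing. \tag{2}$$

The positive operator $\sum_{|S|\le u}\Pi_S^I$ is central in the algebra of the block group. On an irreducible of total level at most $u$, its trace is at least $\prod_b\binom q{k_b}f^{\bar\mu_b}$, which is at least the dimension by (1). So this operator dominates $\mathsf e_u^I$.

For $u\ge n/q$, the sum has at most $q^u(1+1/q)^n\le(eq)^u$ terms. Since $\|Fp\|_4^2=\|FpF^*\|_2$ for any projection $p$, we obtain
$$\|F\,\mathsf e_u^I\|_4^4\le (eq)^{2u}\max_{|S|\le u}\|F\,\Pi_S^I\|_4^4\qquad(u\ge n/q). \tag{3}$$
The same holds with the projections on the left.

**Lemma 3.** *Let $g_1,\dots,g_r$ be independent sweeps of a cube $\Omega$, and let $f_x:\Omega^r\to[0,\infty)$. Then*
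$$\mathbb E\prod_{x\in\Omega}f_x(g_1x,\dots,g_rx)\le\prod_x\|f_x\|_{L^2},$$
*where $\Omega^r$ carries the uniform probability measure.*

*Proof.* By successive conditioning we may take $r=1$. For one switch with endpoints $a,b$, Cauchy–Schwarz gives
$$\frac{f(a)f'(b)+f(b)f'(a)}2\le\Big(\frac{f(a)^2+f(b)^2}2\Big)^{1/2}\Big(\frac{f'(a)^2+f'(b)^2}2\Big)^{1/2}.$$
So we may remove the last step if we replace each $f_x$ by its root mean square in the last direction. Repeat for all $d$ steps. ∎

## 3. Cycles of spread matchings

A *matching* is a set of disjoint edges of $K_{N,N}$, not necessarily perfect. Let $\operatorname{cyc}(g,g')$ be the number of cycles formed by two matchings, with a common edge counted as a cycle. For a nonnegative weight $w$ on matchings and a parameter $K$, put
$$w\langle A\rangle=\sum_{g\supset A}w(g),\qquad |w|=w\langle\varnothing\rangle,\qquad [w]=\max_A K^{|A|}w\langle A\rangle .$$

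**Proposition 4.** *Let $L\ge\max(2,\log N)$ and $K=L^9$. Then*
$$\sum_{g,g'}w(g)w'(g')\,2^{\operatorname{cyc}(g,g')}\le e^{CN/L}\,[w]\,[w'] .$$

We first show that independent samples from one law cannot form many cycles unless they have an appreciable chance of sharing many edges.

**Lemma 5.** *Let $L\ge\max(2,\log N)$, and let $g,g'$ be independent matchings with law $\nu$. Put $\beta(\nu)=\log\mathbb E(1+L^8)^{|g\cap g'|}$. Then*
$$\mathbb E\operatorname{cyc}(g,g')\le C\big(N/L+\beta(\nu)\big).$$

*Proof.* **Step 1: making the marginals stable.** For a law with edge marginals $p(e)$, put $\Phi=\sum_ep(e)\log p(e)$, which lies in $[-2NL,0]$. Choose laws $\nu_1,\nu_2\ll\nu$ maximizing
$$\mathbb E_{\nu_1\otimes\nu_2}\operatorname{cyc}+L^{-2}\big(\Phi(\nu_1)+\Phi(\nu_2)\big)-L\big(\mathrm{KL}(\nu_1\|\nu)+\mathrm{KL}(\nu_2\|\nu)\big).$$
Comparison with $(\nu,\nu)$ gives
$$\mathbb E_{\nu\otimes\nu}\operatorname{cyc}\le\mathbb E_{\nu_1\otimes\nu_2}\operatorname{cyc}+4N/L,\qquad \mathrm{KL}(\nu_i\|\nu)\le3N/L. \tag{4}$$

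Let $p_i$ be the marginals of $\nu_i$. When $\nu_i\langle A\rangle>0$, let $\nu_i^A$ be $\nu_i$ conditioned to contain $A$, with marginals $p_i^A$.

Along the line $\nu_i+s(\nu_i^A-\nu_i)$, the objective has derivative zero at $s=0$, because small $s$ of either sign is allowed. Its value at $s=1$ is at most its value at $s=0$. Subtracting the first-order terms gives
$$\sum_e\Big(p_i^A(e)\log\frac{p_i^A(e)}{p_i(e)}-p_i^A(e)+p_i(e)\Big)\le L^3\,\mathrm{KL}(\nu_i^A\|\nu_i).$$
Every summand is nonnegative, and it is at least $p_i^A(e)$ when $p_i^A(e)>8p_i(e)$. Hence
$$\sum_{e:\ p_i^A(e)>8p_i(e)}p_i^A(e)\le L^3\log\frac1{\nu_i\langle A\rangle}. \tag{5}$$
From now on, $g_1\sim\nu_1$ and $g_2\sim\nu_2$ are independent.

**Step 2: heavy edges.** Put $\tau=L^{-7}$ and $H_i=\{e:p_i(e)>\tau\}$, so that $|H_i|\le NL^7$. By Cauchy–Schwarz,
$$\mathbb E_\nu2^{|g\cap H_i|}=\sum_{A\subset H_i}\nu\langle A\rangle\le\Big(\sum_AL^{8|A|}\nu\langle A\rangle^2\Big)^{1/2}(1+L^{-8})^{|H_i|/2}\le e^{(\beta(\nu)+N/L)/2}.$$
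The entropy inequality and (4) give $\mathbb E|g_i\cap H_i|\le C(N/L+\beta(\nu))$. This bounds the expected number of cycles using a *heavy* edge, meaning an edge of $g_i$ that lies in $H_i$. Also, at most $N/L$ cycles have more than $2L$ edges.

**Step 3: the remaining cycles.** A *trail* is a walk $\Gamma=(e_1,\dots,e_l)$ from a left vertex, whose edges are coloured $1,2,1,2,\dots$, with no coloured edge repeated. Let $\pi(\Gamma)$ be the probability that it is present, meaning that each edge of colour $i$ lies in $g_i$.

For a fixed length and starting vertex, at most one trail is present. Thus, summing over trails of one fixed length $l\le2L$,
$$\sum_\Gamma\pi(\Gamma)\le N,\qquad\sum_\Gamma\pi(\Gamma)\log\frac1{\pi(\Gamma)}\le N(l\log N+1)\le CNL^2. \tag{6}$$
The probability $\pi(\Gamma)$ is a product of factors $p_i^A(e_j)$, where $i$ is the colour of $e_j$ and $A$ consists of the earlier edges of that colour. Call step $j$ *boosted* if its factor exceeds $8p_i(e_j)$. A step that is neither boosted nor heavy has factor at most $8\tau$.

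Traverse each remaining cycle from a left vertex. There are two cases.

*No step is boosted.* The last edge is determined by the earlier ones and has factor at most $8\tau$. By (6), the expected number of such cycles is at most $16\tau LN$.

*The first boosted step is step $l$.* Then $l\geq 3$. Fix $\Gamma=(e_1,\dots,e_{l-2})$. The edge $e_{l-1}$ is determined by $\Gamma$ and $e_l$, and has factor at most $8\tau$. The factor of $e_l$ does not involve $e_{l-1}$. By (5), its sum over boosted choices of $e_l$ is at most $L^3\log(1/\pi(\Gamma))$. Summing over $\Gamma$ and $l$ with (6) gives at most $C\tau L^6N=CN/L$.

Together with (4), this proves the lemma. ∎

*Proof of Proposition 4.* For sets $S,S'$ of left and right vertices, write $g:S\to S'$ if $g$ matches $S$ exactly onto $S'$. Both $g$ and $g'$ do so precisely when $S\cup S'$ is a union of their cycles. So the sum in question equals
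$$\sum_{S,S'}w(g:S\to S')\,w'(g:S\to S'). \tag{7}$$
By Cauchy–Schwarz we may take $w'=w$. Call the resulting sum $Q(w)$.

Let $w$ maximize $Q(w)/|w|$ over nonzero weights with $[w]\le1$, and call the maximum $Q_*$. It is attained, since $Q(w)/|w|\le2^N|w|$ tends to zero with $w$. It suffices to show that $\log Q_*\le CN/L$.

Let $\widetilde{\mathbb E}$ be expectation under the law $w(g)w(g')2^{\operatorname{cyc}(g,g')}/Q(w)$. For $|A|=a$, let $w_A$ be obtained by restricting $w$ to matchings containing $A$ and then deleting $A$. Then $[K^aw_A]\le1$, so $Q(w_A)\le K^{-a}Q_*|w_A|$. Therefore
$$\widetilde{\mathbb E}\binom{|g\cap g'|}a=\frac1{Q(w)}\sum_{|A|=a}2^aQ(w_A)\le\Big(\frac2K\Big)^a\binom Na .$$
It follows that $\widetilde{\mathbb E}(1+L^8)^{|g\cap g'|}\le e^{2N/L}$.

By (7), the tilted law is a mixture of laws of the form $\nu\otimes\nu$. By Jensen's inequality, the average of $\beta(\nu)$ over this mixture is at most $2N/L$. Lemma 5 gives $\widetilde{\mathbb E}\operatorname{cyc}\le CN/L$. Finally,
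$$|w|\ge|w|^2=Q(w)\,\widetilde{\mathbb E}\,2^{-\operatorname{cyc}}\ge Q(w)\,2^{-CN/L}.\qquad∎$$

## 4. The Beneš recursion

For $i=0,1$, let $w_i$ be a nonnegative weight on bijections $\sigma_i:X_i\to Y_i$. Fix disjoint *input pairs*, each joining $X_0$ to $X_1$, and disjoint *output pairs*, each joining $Y_0$ to $Y_1$. Some points may be unpaired.

Let $h$ and $h'$ swap the input pairs and output pairs, respectively, according to independent fair coins. Let $\operatorname{cyc}(\sigma)$ count the cycles formed by the pairs and the graph of a bijection $\sigma$. Define the *merge* of $w_0$ and $w_1$ by
$$w(\sigma)=\sum_{\sigma_0,\sigma_1}w_0(\sigma_0)w_1(\sigma_1)\,2^{\operatorname{cyc}(\sigma_0\sqcup\sigma_1)}\,\mathbb P\big(h'(\sigma_0\sqcup\sigma_1)h=\sigma\big).$$

**Lemma 6.** *If $N=|X_0|+|X_1|$, $L\ge\max(2,\log N)$ and $K=L^9$, then $[w]\le e^{CN/L}[w_0][w_1]$.*

*Proof.* Fix a partial bijection $A$. Given $h,h'$, the condition $\sigma\supset A$ says that $\sigma_0\sqcup\sigma_1$ contains $A'=\{(hx,h'y):(x,y)\in A\}$. This requires $(h,h')$ to be *admissible*: each edge of $A'$ must join $X_i$ to $Y_i$ for some $i$.

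Link two edges of $A$ if they touch a common pair. Let $b$ be the number of linked classes that touch at least one pair. Flipping one coin touched by a class destroys its admissibility, and different classes use different coins. So $(h,h')$ is admissible with probability at most $2^{-b}$.

On the other hand, each cycle meeting $A'$ contains one of these classes. So there are at most $b$ such cycles, and their contribution $2^b$ is cancelled.

For the other cycles, regard input pairs as left vertices and output pairs as right vertices. The edges of $\sigma_i\setminus A'$ with both ends paired form a matching $g_i$. Write $A'=A'_0\sqcup A'_1$. The weight $w_i\mathbf 1_{\sigma_i\supset A_i'}$ induces a weight on $g_i$ whose norm $[\,\cdot\,]$ is at most $K^{-|A'_i|}[w_i]$. The cycles avoiding $A'$ are those formed by $g_0,g_1$. Proposition 4 now gives
$$w\langle A\rangle\le e^{CN/L}K^{-|A|}[w_0][w_1].\qquad∎$$

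Put $\Delta_m=nd\,2^{-m/10}$.

**Proposition 7.** *Let $m\le d$ and $q=2^m\ge d^{10}$. If $u\ge\Delta_m$ and $|S|\le u$, then*
$$\|P_{[m+1,d]}\Pi_S^{[1,m]}\|_4\le e^{Cmu},\qquad\|P_{[m+1,d]}\,\mathsf e_u^{[1,m]}\|_4\le e^{Cmu}.$$

*Proof.* Let $B_m$ be the uniform measure on permutations of the $m$-cube. Define $B_{j+1}=P_{j+1}(B_j\otimes B_j)P_{j+1}$ on the $(j+1)$-cube. Then $\|P_{[m+1,d]}\Pi^{[1,m]}_\varnothing\|_4^4=\|B_d\|_2^2$. By (2) and (3), it suffices to show that $\|B_d\|_2^2\le e^{C\Delta_m}$.

Take $L=q^{1/10}\ge d$ and $K=L^9\le q/e$. Put $w_j(\sigma)=(2^j)!\,B_j(\sigma)^2$. Since $q!/(q-a)!\ge(q/e)^a$, we have $[w_m]=1$.

Write $N=2^j$, and use the switches of step $j+1$ as input and output pairs. Each permutation $\sigma$ of the $(j+1)$-cube has exactly $2^{\operatorname{cyc}(\sigma)}$ factorizations $h'(\sigma_0\sqcup\sigma_1)h$. Indeed, along each cycle the cards must be assigned alternately to the two halves. Every factorization has $\operatorname{cyc}(\sigma_0\sqcup\sigma_1)=\operatorname{cyc}(\sigma)$.

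By Cauchy–Schwarz,
$$B_{j+1}(\sigma)^2\le 2^{-4N}\,2^{\operatorname{cyc}(\sigma)}\sum_{\text{factorizations}}B_j(\sigma_0)^2B_j(\sigma_1)^2 .$$
Since $\binom{2N}N\le2^{2N}$, the weight $w_{j+1}$ is pointwise at most the merge of $w_j$ with itself. Lemma 6 gives $[w_{j+1}]\le e^{C2^j/L}[w_j]^2$. Hence $\|B_d\|_2^2=|w_d|\le e^{Cnd/L}$. ∎

## 5. Low levels

### Paths and contacts

A card moving from $x$ to $y$ in a sweep is at $(y_{\le j},x_{>j})$ after step $j$. Thus its endpoints determine its path. Two paths are *in contact* at step $j$ if they use the same switch, that is, if they have the same $(y_{<j},x_{>j})$.

For a set of labels $A$ and $x,y\in\Omega^A$, let $T_A(x,y)$ be the probability that a sweep takes $x$ to $y$. We set this kernel, and all later kernels of the shuffle, to zero on non-injective tuples. It vanishes if two paths ever occupy the same position at the same time. Otherwise each pair of paths has at most one contact, and
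$$T_A(x,y)=n^{-|A|}\,2^{\#\text{contacts}}. \tag{8}$$

Call a family of paths *crowded* if every component of its contact graph has at least $16$ members. Let $M_A=T_A\mathbf 1_{\rm crowded}$.

**Lemma 8.** *If $|A|=r\geq 1$ and $\rho=(r/n)^r$, then $\|M_A\|_4^4\le d^{Cr}\rho^{9/8}$.*

*Proof.* The *occupation history* of $r$ cards is the sequence of sets they occupy. Let $\mathcal E$ be an event determined by this history, and put $M=T_A\mathbf 1_{\mathcal E}$. We first show that
$$\|M\|_4^4\le d^{Cr}\rho\sum_{|Z|=r}\mathbb P_Z(\mathcal E)^2, \tag{9}$$
where $Z$ is the starting set.

Consider two routings, $z\to x$ and $z\to y$. Their contacts at step $j$ form two matchings on $A$. Suppose these have $e_j$ and $e'_j$ edges and together form $c_j$ cycles. Put $X=\sum_jc_j$.

Fix injective $x,y$, and choose the coordinates of $z$ in the order $j=d,\dots,1$. The coordinates already chosen determine the two matchings at step $j$. The $j$-th coordinates must properly two-colour their union, which leaves $2^{r-e_j-e_j'+c_j}$ choices. So (8) gives
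$$\sum_zT_A(z,x)T_A(z,y)\,2^{-X}=n^{-r}.$$
By Cauchy–Schwarz,
$$\|M\|_4^4=\sum_{x,y}\Big(\sum_zM(z,x)M(z,y)\Big)^2\le n^{-r}\sum_{z,x,y}M(z,x)M(z,y)\,2^X. \tag{10}$$

Now run two independent sweeps from $z$, and condition on both occupation histories. A card alone at a switch moves deterministically. The coins at doubly occupied switches remain independent and fair.

For each $[1,j]$-block, card identities define a bijection between its two occupied sets after step $j$. Weight the law of this bijection by a factor $2$ for each cycle created in the block up to step $j$. The resulting weight is exactly the merge of the weights of the two half-blocks.

Take $L=d$ and $K=d^9$. At $j=0$, an occupied position has norm $K$ and an empty one has norm $1$. Lemma 6 bounds the conditional expectation of $2^X$ by $K^re^{Crd/L}\le d^{Cr}$. Since $r!/n^r\le\rho$, (10) proves (9).

Being crowded is determined by the occupation history, because the contact components are the components of the union of the paths in the switching network. In any realization of a full sweep, the number of crowded $r$-sets of cards is at most
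$$\Lambda=d^{Cr}\rho^{-1/16}.$$
To see this, choose a root in each component, in at most $(16en/r)^{r/16}$ ways. Then describe a walk around a spanning tree of each component. This takes at most $2r$ symbols, each a step number or "next root".

Hence $\sum_Z\mathbb P_Z(\text{crowded})\le\Lambda$, and the same holds for the reversed sweep. Let $\mathcal Y$ be the family of final sets from which the reversed sweep is crowded with probability greater than $\rho^{1/4}$. Then $|\mathcal Y|\le\Lambda\rho^{-1/4}$. Split $M_A$ according to whether the final set lies in $\mathcal Y$.

For the part outside $\mathcal Y$, apply (9) to the reversed sweep. This gives $d^{Cr}\Lambda\rho^{5/4}$.

For the other part, Lemma 3 shows that a given $r$-set is mapped onto another given $r$-set with probability at most $\rho^{1/2}$. So from every start, the final set lies in $\mathcal Y$ with probability at most $\Lambda\rho^{1/4}$. Then (9) gives $d^{Cr}\Lambda^2\rho^{5/4}$. Both bounds are at most $d^{Cr}\rho^{9/8}$. ∎

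### Cancellation

Let $\mathcal H_k$ be the space of functions on $\Omega^k$ that are supported on injective tuples and sum to zero in each coordinate. By (1), it contains each $V_\lambda$ of level $k$ with multiplicity $f^{\bar\lambda}$. Hence
$$\|\mathsf e_kF\|_4^4\le\binom nk\,\big\|F|_{\mathcal H_k}\big\|_4^4. \tag{11}$$

**Proposition 9.** *For integers $\ell\ge0$ and $1\le k\le2^{-13\ell}n$,*
$$\big\|P_{[1-\ell,d+\ell]}|_{\mathcal H_k}\big\|_4^4\le\big(d^C\,2^{-\ell/100}\,k/n\big)^k .$$

*Proof.* Define
$$\widetilde T(x,y)=\sum_{A\subset[k]}(-1/n)^{k-|A|}\,T_A(x_A,y_A).$$
The terms with $A\ne[k]$ annihilate $\mathcal H_k$, so $\widetilde T=T_{[k]}$ there. It suffices to bound $\|R\widetilde TR'\|_4$, where $R$ and $R'$ are the $k$-card kernels of the $\ell$ steps before and after the sweep.

If some path has no contact, (8) shows that the terms of $\widetilde T(x,y)$ cancel in pairs. For a nonzero term $T_A$, let $J\subset A$ be the union of the contact components within $A$ of size at least $16$. The other components contain at most $8k$ contacts. Therefore
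$$|\widetilde T|\le2^{9k}\sum_{J\subset[k]}W_J,\qquad W_J(x,y)=M_J(x_J,y_J)\,O(x_{J^c},y_{J^c}).$$
Here $M_\varnothing=1$, and we write $r=|J|$ and $k'=k-r$. The matrix $O$ depends on $(x_J,y_J)$. It equals $n^{-k'}$ times the indicator that every path in $J^c$ has a contact with another of the $k$ paths.

We use the following fact, which follows by expanding the trace:
$$\text{if the blocks of }W\text{ satisfy }\|W_{ab}\|_2\le m_{ab},\text{ then }\|W\|_4\le\|(m_{ab})\|_4 . \tag{12}$$

**The size of $O$.** Fix the paths in $J$, and give the other paths independent uniform endpoints. A random path touches a given path with probability at most $p=2d/n$.

Contract $J$ to one root vertex. The *rank* of the resulting graph is the number of edges in a spanning forest. Choose the non-root vertices of a forest and their parents, and integrate out the leaves first. This gives
$$\mathbb P(\text{rank}\ge j)\le2^k(kp)^j. \tag{13}$$
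On the support of $O$, the rank is at least $k'/2$. So
$$\|O\|_2^2=\mathbb P(O\ne0)\le d^{Ck}(k/n)^{k'/2}. \tag{14}$$

**Case $r>k/100$.** The matrices $R,R'$ are contractions. By (12), (14) and Lemma 8,
$$\|RW_JR'\|_4^4\le d^{Ck}(k/n)^{k+r/8}\le d^{Ck}(k/n)^k\,2^{-\ell k/100}.$$

**Case $r\le k/100$.** Subscripts on $R,R'$ will denote their kernels on subsets of the labels. We claim that
$$\|R_{J^c}OR'_{J^c}\|_2^2\le d^{Ck}(k/n)^{k'/2}\,2^{-\ell k'/10}. \tag{15}$$

Call two paths *near* if they satisfy the condition for a contact when the last $\ell$ coordinates of $x$ and the first $\ell$ coordinates of $y$ are ignored. These are the only coordinates that $R$ and $R'$, respectively, can change. The near graph satisfies (13) with $p=2d\,4^\ell/n$.

Write $O=O_1+O_2$, where $O_1$ is the part on which the near graph has rank at least $3k'/5$. Then
$$\|O_1\|_2^2\le d^{Ck}(k/n)^{k'/2}\,(2^{12\ell}k/n)^{k'/10},$$
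which is within the bound (15).

On the support of $O_2$, the near graph has more than $2k'/5$ components avoiding $J$, each of size at least two. So more than $k'/5$ of them are pairs. The near graph, and hence these pairs, is determined by the row and column indices of $R_{J^c}O_2R'_{J^c}$.

Each such pair must be in actual contact. Since $2\ell\le d$, its two paths must then agree either in the last $\ell$ coordinates of $x$ or in the first $\ell$ coordinates of $y$.

In one step, the probability that $a$ given disjoint pairs all receive equal new coordinates is at most $2^{-a/2}$. Indeed, this is impossible for a pair sharing a switch. Otherwise each pair imposes a parity condition on two coins, and each coin occurs in at most two conditions.

Apply this to $R$ run forward and to $R'$ run backward, and sum over the two alternatives for each pair. Every entry of $R_{J^c}O_2R'_{J^c}$ is then at most $n^{-k'}2^k2^{-\ell k'/10}$. The sum of all its entries is at most $n^{k'}\mathbb P(O\neq0)$. Multiplying these bounds and using (14) proves (15).

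Finally, counting occupied switches at each step gives $R\le2^{\ell r}R_J\otimes R_{J^c}$ entrywise, and likewise for $R'$. So each block of $RW_JR'$, indexed by the positions of the cards in $J$, has 2-norm at most
$$2^{2\ell r}\,\max_{x_J,y_J}\|R_{J^c}OR'_{J^c}\|_2$$
times the corresponding entry of $R_JM_JR'_J$. By (12), (15) and Lemma 8,
$$\|RW_JR'\|_4^4\le d^{Ck}(k/n)^k\,2^{8\ell r-\ell k'/5}\le d^{Ck}(k/n)^k\,2^{-\ell k/10}.$$
Summing over $J$ completes the proof. ∎

## 6. Contraction by one sweep

We need a weak contraction estimate, to be applied in small blocks. A stronger one is in [10]. We give a short proof from the results above.

**Lemma 10.** *There is $\kappa_0>0$ such that $\|T(\lambda)\|_{\rm op}\le e^{-\kappa_0k/d}$ for every $d\geq 1$ and every $\lambda$ of level $k$. Consequently, for an interval $I$ of $m\le d$ directions,*
$$\|P_I(1-\mathsf e_u^I)\|_{\rm op}\le e^{-\kappa_0u/m}. \tag{16}$$

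*Proof.* The consequence holds because $P_I$ is a product of independent sweeps of the $I$-blocks. Let $\kappa(d)\le1$ be the largest constant such that $\|T(\lambda)\|_{\rm op}\le e^{-\kappa(d)k}$ for all $\lambda$.

First, $\kappa(d)\ge n^{-10}$. Suppose that a unit vector $v$ in a nontrivial irreducible has $\|Tv\|^2=1-\delta$. Each successive projection moves the current vector by at most $\sqrt\delta$. So each switch transposition moves $v$ by at most $2d\sqrt\delta$. Every permutation is a product of at most $n^2$ such transpositions. Averaging over $S_n$ gives $1\le2dn^2\sqrt\delta$, and the bound follows.

Now let $d$ be large. Proposition 9 with $\ell=0$ gives a constant $A$ such that $\|T(\lambda)\|_{\rm op}\le e^{-k}$ for $k\le n/d^A$. So suppose $k>n/d^A$.

If $\lambda$ has more than $n/2$ rows, then $P_1(\lambda)=0$ by Young's rule. Otherwise $\lambda$ meets at most $\max(\lambda_1,n/2+1)$ antidiagonals. Filling these successively, each in any order, gives standard tableaux. Hence
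$$f^\lambda\ge2^{\min(k,\,n/2-1)}\ge2^{k/4}.$$

Take $m=\lceil10(A+2)\log_2d\rceil$ and $u=ck/m$, with $c$ small. Then $u\ge\Delta_m$. Split $P_{[1,m]}$ using $\mathsf e_u^{[1,m]}$, and apply Proposition 7:
$$\|T(\lambda)\|_{\rm op}\le e^{-\kappa(m)u}+e^{Cmu}(f^\lambda)^{-1/4}\le e^{-c\kappa(m)k/m}+e^{-k/40}.$$
Since $\kappa(m)\ge2^{-10m}=d^{-O(1)}$, both exponents tend to $-\infty$. Thus $\kappa(d)\ge c'\kappa(m)/m$ for all large $d$. For large $d$ we also have $m<d$ and $c'/m^2\ge1/d$. Induction gives $\kappa(d)\ge\kappa_0/d$. ∎

## 7. High levels

We now show that a sweep has exponentially small 4-norm on high levels, once its first and last few steps are replaced by uniform permutations of blocks.

**Proposition 11.** *Let $d$ be large, $2m\le d$, $q=2^m\ge d^{10}$ and $k\le n$. Suppose that $\Delta_m\le u\le k^2/(nd^3)$ and $|S|,|S'|\le u$. Then*
$$\big\|\mathsf e_{\ge k}\,\Pi_{S'}^{[d-m+1,d]}\,P_{[m+1,d-m]}\,\Pi_S^{[1,m]}\big\|_4\le\exp\big(-ck^2/(nd)\big).$$

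We need two tools. Let $\gamma$ denote a standard complex Gaussian measure, with $\mathbb E|z_i|^2=1$ in each coordinate.

**Föllmer's theorem** ([15, Proposition 1 and Theorem 2], in complex normalization). Let $D=\mathrm{KL}(\mu\|\gamma)<\infty$. There are a complex Brownian motion $(B_s)$ with $B_1\sim\gamma$, and an adapted process $(u_s)$, such that $B_1+\int_0^1u_s\,ds\sim\mu$ and $\mathbb E\int_0^1|u_s|^2ds=D$. For every adapted $(v_s)$, the law of $B_1+\int_0^1v_s\,ds$ has relative entropy at most $\mathbb E\int_0^1|v_s|^2ds$ with respect to $\gamma$.

Put $B=B_1$ and $U=\int_0^1u_s\,ds$. Taking $v_s=\zeta u_s$ gives
$$B+U\sim\mu,\qquad\mathbb E|U|^2\le D,\qquad\mathrm{KL}\big(\operatorname{law}(B+\zeta U)\,\|\,\gamma\big)\le|\zeta|^2D\quad(\zeta\in\mathbb C). \tag{17}$$

The second tool is a bound on random permanents.

**Lemma 12.** *Let $Z$ be an $N\times N$ complex matrix with $\|Z\|_{\rm op}\le N$ and $\|Z\|_2\le2N$. Partition $[N]$ into $q$ equal classes. Let $x_i,y_i$ be uniform in class $i$, all independent. For $I,J\subset[q]$ of size $j$, put*
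$$p_{I,J}(Z)=\frac1{j!}\operatorname{per}\,(Z_{x_a,y_b})_{a\in I,\,b\in J}.$$
*Then $\|p_{I,J}(Z)\|_{L^2}\le e^{q-j}\exp(Cq^{9/10})$.*

*Proof.* Write $Z=Z_1+Z_2$, where $Z_1$ retains the singular values exceeding $q^{-1/4}N$. Its rank is $R\le4\sqrt q$. Let $\mathrm{Sym}$ be the projection onto symmetric tensors.

Write $(Z_1)_{xy}=\langle v_x,w_y\rangle$ in $\mathbb C^R$, where $\sum v_xv_x^*$ and $\sum w_yw_y^*$ both have operator norm at most $N$. Then
$$p_{I,J}(Z_1)=\Big\langle\mathrm{Sym}\bigotimes_{a\in I}v_{x_a},\ \mathrm{Sym}\bigotimes_{b\in J}w_{y_b}\Big\rangle.$$
For $\xi$ uniform on the unit sphere, $\mathrm{Sym}=\binom{j+R-1}j\mathbb E(\xi\xi^*)^{\otimes j}$. For each unit $\xi$, we have $\sum_a\mathbb E|\langle\xi,v_{x_a}\rangle|^2\le q$. By AM–GM, each of the two symmetrized tensors has expected squared norm at most $(q+1)^R(q/j)^j$. They are independent, so
$$\|p_{I,J}(Z_1)\|_{L^2}\le(q+1)^Re^{q-j}. \tag{18}$$

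Next let $|I'|=|J'|=l$. Enlarge the expectation to a sum over all ordered tuples, in which each choice of rows and columns appears $l!^2$ times. This gives
$$\|p_{I',J'}(Z_2)\|_{L^2}^2\le\frac{(q/N)^{2l}}{l!^2}\,\|\mathrm{Sym}\,Z_2^{\otimes l}\|_2^2 .$$
We have $\operatorname{tr}(Z_2^*Z_2)^a\le4q^{-(a-1)/2}N^{2a}$. Expanding $\mathrm{Sym}$ over permutations and their cycles gives
$$\|\mathrm{Sym}\,Z_2^{\otimes l}\|_2^2\le\frac{N^{2l}}{l!}\prod_{i=0}^{l-1}(4+iq^{-1/2})\le\frac{N^{2l}(5\sqrt q)^l}{l!}.$$
Hence
$$\|p_{I',J'}(Z_2)\|_{L^2}\le(3q^{5/4})^l/l!^{3/2}. \tag{19}$$

Expand the permanent of $Z_1+Z_2$. The part of degree $l$ in $Z_2$ is $\binom jl$ times an average of products $p_{I',J'}(Z_2)\,p_{I\setminus I',J\setminus J'}(Z_1)$, whose two factors are independent. By (18) and (19),
$$\|p_{I,J}(Z)\|_{L^2}\le e^{q-j}(q+1)^R\sum_{l\ge0}\frac{(9q^{9/4})^l}{l!^{5/2}}\le e^{q-j}\exp(Cq^{9/10}).$$
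The last step uses $\sum_l x^l/l!^{5/2}\le\exp(\frac52x^{2/5})$. ∎

*Proof of Proposition 11.* Put $N=n/q$ and
$$F=P_{[m+1,d-m]}\,\Pi_S^{[1,m]}\,P_{[m+1,d-m]}^*,\qquad\Pi'=\Pi_{S'}^{[d-m+1,d]}.$$
The fourth power of the norm to be bounded is $\|\mathsf e_{\ge k}\Pi'F\Pi'\|_2^2$.

Call a subcube with its last $m$ coordinates fixed a *slab*. There are $q$ slabs, each of size $N$, and $F$ acts independently within them.

**Step 1: a Gaussian encoding.** The measure $\Pi'$ is uniform on a Young subgroup $H$ with $M\le N+u\le2u$ orbits. Let $r:\Omega\to[M]$ label the orbits. For $\phi\in\mathbb C[S_n]$ and an $M\times M$ matrix $Z$, define
$$G_\phi(Z)=\sum_g\phi(g)\prod_{x\in\Omega}Z_{r(gx),r(x)}.$$
This polynomial is homogeneous of degree $n$.

Its monomials $\prod Z_{ab}^{t_{ab}}$ correspond to the double cosets of $H$. Such a coset has size $|H|^2/\prod t_{ab}!$. Under $\gamma$, the monomials are orthogonal, with squared norms $\prod t_{ab}!$. So for $H$-bi-invariant $\phi$,
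$$\|G_\phi\|_{L^2(\gamma)}^2=\frac{|H|^2}{n!}\,\|\phi\|_2^2. \tag{20}$$
By Stirling's formula,
$$\log\frac{|H|^2}{n!}=\Theta+O(ud),\qquad\Theta:=n\log(q/N)-n. \tag{21}$$

Let $G=G_F=G_{\Pi'F\Pi'}$, and let $G_*$ be the polynomial of $\mathsf e_{\ge k}\Pi'F\Pi'$. Since $ud\le k^2/(nd^2)$, it suffices to prove that
$$\log\|G_*\|^2_{L^2(\gamma)}\le\Theta+O(ud)-ck^2/(nd). \tag{22}$$

**Step 2: Gaussian moments.** Put $I'=[d-m+1,d]$. By (2), the identity $\Pi_\varnothing^{I'}=\Pi_\varnothing^{I'}P_{I'}$, and Proposition 7,
$$\|\Pi'F\Pi'\|_2\le q^{2u}\,\|P_{I'}FP_{I'}^*\|_2=q^{2u}\,\|P_{[m+1,d]}\Pi_S^{[1,m]}\|_4^2\le e^{O(ud)}.$$
Hence
$$\log\mathbb E_\gamma|G|^2\le\Theta+O(ud). \tag{23}$$

Also $G=G^0G^1$, where $G^i$ is the polynomial of the half-cube $\{x_d=i\}$. The same argument applies to each half. It has $n/2$ positions, and its $N$ outer blocks have size $q/2$. This gives
$$\log\mathbb E_\gamma|G^i|^2\le\log\frac{(q/2)!^{\,2N}}{(n/2)!}+O(ud)=\tfrac12(\Theta-n\log2)+O(ud).$$
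By Cauchy–Schwarz,
$$2\log\mathbb E_\gamma|G|\le\Theta-n\log2+O(ud). \tag{24}$$

**Step 3: a pointwise bound.** Define a norm by $\|Z\|_\diamond^2=\frac12(\|Z\|_{\rm op}^2+\|Z\|_2^2)$. We claim that
$$\log|G(Z)|^2\le n\log\big(\|Z\|_\diamond^2/N^2\big)+O(ud). \tag{25}$$
By homogeneity, take $\|Z\|_\diamond=N$. The polynomial $G$ is a product over slabs. The map $r$ is injective on each slab, so each factor depends on an $N\times N$ submatrix of $Z$. That submatrix satisfies the hypotheses of Lemma 12.

Partition a slab into $q$ classes according to the first $m$ coordinates. Its random permutation is $g'hg^{-1}$. Here $h$ has the law induced by $\Pi_S^{[1,m]}$, and $g,g'$ consist of independent sweeps of the classes. The slab's factor is therefore $\mathbb E\prod_zZ_{r(g'hz),r(gz)}$.

Average over $h$ first. Each $[1,m]$-block contributes a normalized permanent, times one matrix entry for each of its points in $S$. Take absolute values, and apply Lemma 3 to the $2q$ sweeps. This bounds the expectation by the product of the $L^2$ norms of the block contributions, with independent uniform points in each class.

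A single entry has $L^2$ norm at most $2q$. By Lemma 12, a block with $s$ points in $S$ contributes at most $(2eq)^s\exp(Cq^{9/10})$. The product over all $n/q$ blocks is $e^{O(ud)}$. This proves (25).

**Step 4: high level forces a small operator norm.** Put $\mathbf v=\bigotimes_xe_{r(x)}\in(\mathbb C^M)^{\otimes n}$, with $S_n$ permuting the factors. Then $G_\phi(Z)=\langle\mathbf v,\phi\,Z^{\otimes n}\mathbf v\rangle$.

Fix a unit vector $\xi$, and write $Z=Z'+(Z\xi)\xi^*$. The part of $Z^{\otimes n}\mathbf v$ of degree $j$ in $Z\xi$ is a sum of tensors, each fixed by a copy of $S_j$. By (1), $\mathsf e_{\ge k}$ annihilates it when $j>n-k$. So $G_*$ has degree at most $n-k$ in $Z\xi$.

We may assume $G_*\ne0$. Let $\gamma_*$ be the probability measure proportional to $|G_*|^2\gamma$. Under $\gamma$, the vector $Z\xi$ is standard Gaussian and independent of $Z'$. Homogeneous polynomials of different degrees are orthogonal on spheres. So under $\gamma_*$, the variable $|Z\xi|^2$ is a mixture of $\mathrm{Gamma}(M+j,1)$ variables with $j\le n-k$.

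Put $\mathcal A=\{\|Z\|_{\rm op}^2\le n-k/2\}$, and note that $M\le 2k/d^3$. Apply the Gamma tail bound on a $1/n$-net of the unit sphere, of size at most $(3n)^{2M}$. This gives
$$\gamma_*(\mathcal A^c)\le\exp\big(O(ud)-ck^2/n\big).$$

By (20), $\langle G,G_*\rangle=\|G_*\|^2$ in $L^2(\gamma)$. Splitting this inner product over $\mathcal A$ and $\mathcal A^c$ gives
$$\|G_*\|\le\|G\mathbf 1_{\mathcal A}\|+\gamma_*(\mathcal A^c)^{1/2}\,\|G\|.$$
In view of (23), it remains to prove (22) with $G\mathbf 1_{\mathcal A}$ in place of $G_*$.

**Step 5: three circles.** Let $\mu$ be the probability measure proportional to $|G|^2\mathbf 1_{\mathcal A}\gamma$, and take $B,U,D$ as in (17). Define
$$\psi(w)=\mathbb E\log|G(U+wB)|^2-D\qquad(w\in\mathbb C).$$
By the definition of $\mu$, we have $\psi(1)=\log\|G\mathbf 1_{\mathcal A}\|^2$.

*On the circle $|w|=\sqrt2$.* Homogeneity, the entropy inequality, (17) and (24) give
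$$\begin{aligned}\psi(w)&=n\log2+2\,\mathbb E\log|G(B+U/w)|-D\\&\le n\log2+2\big(D/2+\log\mathbb E_\gamma|G|\big)-D\ \le\ \Theta+O(ud).\end{aligned} \tag{26}$$

*On the circle $|w|=1/n$.* We have $B+U\in\mathcal A$, $\mathbb E\|B\|_{\rm op}^2\le CM$, and $\sqrt{nM}\le Ckd^{-3/2}$. Thus
$$\mathbb E\|U\|_{\rm op}^2\le\big(\sqrt{n-k/2}+C\sqrt M\big)^2\le n',\qquad n':=n-k/4-1.$$
Together with (17), this gives
$$\mathbb E\|U\|_\diamond^2\le V:=\tfrac12\big(\min(D,n')+D\big).$$
Since $\mathbb E\|B\|_\diamond^2\le M^2$,
$$\mathbb E\|U+wB\|_\diamond^2\le(\sqrt V+M/n)^2\le(1+M/n)(V+1).$$
By (25) and Jensen's inequality,
$$\psi(w)\le n\log(V+1)-D-2n\log N+O(ud).$$
As a function of $D$, the expression $n\log(V+1)-D$ increases up to $n'$ and decreases afterwards. Its maximum is at most $n\log n-n-k^2/(32n)+1$. Therefore
$$\psi(w)\le\Theta+O(ud)-k^2/(32n). \tag{27}$$

*Interpolation.* For each realization of $(B,U)$, the function $\log|G(U+wB)|^2$ is subharmonic in $w$. Its value at $1$ is at most its average against harmonic measure on the boundary of the annulus $1/n<|w|<\sqrt2$. That measure gives the inner circle mass
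$$\frac{\log\sqrt2}{\log(\sqrt2\,n)}=\frac1{2d+1}.$$
The positive parts are integrable, so we may take expectations. By (26) and (27),
$$\psi(1)\le\Theta+O(ud)-\frac{k^2}{32n(2d+1)}.$$
This proves (22). ∎

## 8. Proof of Theorem 2

We may assume that $d$ is large.

**Low levels.** Take $\ell=\lceil A_0\log_2d\rceil$ with $A_0$ a large constant, and put $k_0=\lfloor2^{-13\ell}n\rfloor$. By (11) and Proposition 9, for $s\ge d+2\ell$,
$$\sum_{k=1}^{k_0}\|\mathsf e_kP_{[1,s]}\|_4^4\le\sum_{k\ge1}d^{-k}\le2/d. \tag{28}$$

**Parameters for high levels.** Fix a constant $A$ with $k_0\ge n/d^A$, and put
$$m=\lceil10(2A+5)\log_2d\rceil,\qquad\Delta=\Delta_m,\qquad\kappa=\frac{\kappa_0}{2m}.$$
Then $nd^{-O(1)}\le\Delta\le n/d^{2A+4}$. Proposition 7, applied with $2m$, gives a constant $C_1\geq 1$ such that
$$\|P_{[2m+1,d]}\,\mathsf e_\theta^{[1,2m]}\|_4\le e^{C_1m\theta}\qquad(\theta\ge\Delta). \tag{29}$$
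Put $\Gamma=(2C_1m+2)/\kappa=O(m^2)$ and $u=\Gamma\Delta$. Then $2\Delta\le u\le k_0^2/(nd^3)$.

Define
$$Y(\theta)=\big\|\mathsf e_{\ge k_0}\,P_{[2m+1,d+m]}\,\mathsf e_\theta^{[1,2m]}\big\|_4 .$$
We claim that
$$Y(\theta)\le2e^{-\Delta}\qquad(\Delta\le\theta\le2\Delta). \tag{30}$$

Split the last $m$ steps, $I'=[d+1,d+m]$, using $\mathsf e_u^{I'}$. By (16) and (29), the part of total level above $u$ has norm at most $e^{-\kappa u+2C_1m\Delta}\le e^{-\Delta}$.

For the other part, commute $\mathsf e_u^{I'}$ with $P_{I'}$, discard $P_{I'}$, and apply (3) on both sides. Since $\Pi_S^{[1,2m]}=\Pi_S^{[m+1,2m]}\Pi_S^{[1,2m]}$, its norm is at most
$$e^{Cmu}\max_{|S|,|S'|\le u}\big\|\mathsf e_{\ge k_0}\,\Pi_{S'}^{I'}\,P_{[2m+1,d]}\,\Pi_S^{[m+1,2m]}\big\|_4 .$$
Proposition 11 applies to the sweep $[m+1,d+m]$. It bounds this by $e^{Cmu-cud^2}\le e^{-\Delta}$, which proves (30).

**Finding a block of low total level.** For $i\ge0$, put
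$$I_i=[2mi+1,\,2m(i+1)],\qquad\theta_i=\Delta(1+1/\Gamma)^i.$$
Let $i_*$ be the first index with $\theta_{i_*}\ge n$. Then $i_*=O(\Gamma\log d)=O(\log^3d)$. Let $s\ge d+m+2mi_*$.

In the product $P_{[1,s]}$, expand successively
$$P_{I_i}=\mathsf e^{I_i}_{\theta_i}P_{I_i}+(1-\mathsf e^{I_i}_{\theta_i})P_{I_i},\qquad i=0,1,\dots,$$
and stop as soon as the first summand is chosen. This happens by index $i_*$, where the second summand vanishes.

Consider the term that stops at index $i$. By (16), its earlier factors have combined operator norm at most
$$\exp\Big(-\kappa\sum_{j<i}\theta_j\Big)=e^{-\kappa\Gamma(\theta_i-\Delta)}.$$
After rotating the coordinates and discarding contractions, its 4-norm on levels at least $k_0$ is therefore at most
$$e^{-\kappa\Gamma(\theta_i-\Delta)}\,Y(\theta_i).$$

If $\theta_i\le2\Delta$, this is at most $2e^{-\Delta}$ by (30). If $\theta_i>2\Delta$, then (29) bounds it by $\exp(-\kappa\Gamma\theta_i/2+C_1m\theta_i)=e^{-\theta_i}$. Hence
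$$\|\mathsf e_{\ge k_0}P_{[1,s]}\|_4\le2(i_*+1)e^{-\Delta}.$$

Combine this with (28). Since $2\ell+m+2mi_*=O(\log^4d)$, Theorem 2 follows, and with it Theorem 1. ∎
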